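\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\br}[1]{\langle #1\rangle}
\title{Critical exponents of disordered Dirac fermions in class $C$I}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Nersesyan, Tsvelik and Wenger predicted in 1994 that two-dimensional
Dirac fermions in a random $\mathrm{SU}_2$ gauge field have density of
states $|E|^{1/7}$. We prove this law, in the integrated form
$E^{8/7+o(1)}$, for a microscopic model with independent pointlike
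impurities. These are tubes of flux $\pi$ with random position and
random direction in color space. The law of a tube may have any density
that is bounded above and below. We also find the exponents of the
fractional moments of the Green function and of all multi-point moments
of the zero mode. They do not depend on the law, and they are those of
the Wess--Zumino--Witten model at level $-4$.

The zero mode solves a rational interpolation problem, and given the
interpolating function the tubes form a Coulomb gas of free fermions.
Moving a tube determines the moments of even integer order. A
$\bar\partial$-estimate shows that the moments have no complex zeros,
and this determines all the others.

\medskip\noindent\textsf{Keywords}: random Dirac fermions, disordered
superconductors, density of states, multifractality; rational
interpolation, determinantal processes
\end{abstract}
\maketitle

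\section{Introduction}\label{sect:intro}

In 1994 Nersesyan, Tsvelik and Wenger \cite{ntw} made one of the few
exact predictions in the theory of disordered fermions in two
dimensions. At low energy the quasiparticles of a $d$-wave
superconductor are massless Dirac fermions, and impurity scattering
between two nodes acts on them as a random $\mathrm{SU}_2$ gauge field.
The prediction was that any amount of such disorder changes the density
of states from $|E|$ to $|E|^{1/7}$. The number of states per unit area
between $0$ and $E$ should thus be of order $E^{8/7}$, and energy should
scale as length to the power $-7/4$.

This prediction has a definite place in the general theory. Heinzner,
Huckleberry and Zirnbauer \cite{hhz} proved that the symmetry classes of
disordered fermions correspond to the ten families of classical compact
symmetric spaces. They regarded that result as one half of a program, to
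be justified by the other half, the calculation of disorder averages. In
two dimensions the main goal of such a calculation is to find the
exponents of the critical points. The model of \cite{ntw} is the basic
critical system of class $C$I \cite{asz}. It was later recognized as the
surface theory of a three-dimensional topological superconductor in that
class \cite{srl}.

The difficulty is best seen by comparison with an abelian gauge field.
There the zero mode is the exponential of a linear functional of the
disorder \cite{ac}, and the exponents vary continuously with the
disorder strength \cite{lfsg}. For a non-abelian field there is no such
formula. The effective disorder strength grows with the length scale,
and the exponent $1/7$ belongs to a fixed point at strong coupling.

That fixed point has been identified as a Wess--Zumino--Witten (WZW)
model of level $-4$ by means of replicas, supersymmetry, and a formal
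limit of infinitely strong disorder \cite{ntw,mcw,ckt,bckt}. The same
methods predict a parabolic multifractal spectrum \cite{mcw,caux}, and
there is numerical support \cite{cf}. The continuum WZW model in
question can be written in terms of free fields \cite{gaw}, and it has
been constructed rigorously by Guillarmou, Kupiainen and Rhodes
\cite{gkr}. These works leave open whether a Dirac operator with
independent impurities is really governed by it. To our knowledge, the
exponents have not been proved for any model with short-range
non-abelian disorder.

In this paper we prove them for such a model. We now describe it and
state the results; the details of the definition are in Sect.\
\ref{sect:model}.

Space is a round sphere $S$ of area $\pi(n+1)$, where $n$ is a large odd
number. It is pierced by $n+1$ infinitely thin flux tubes at points
$a_0,\dots,a_n$. The $j$-th tube carries a complex line $\ell_j$ in color
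space $\C^2$. The color components along $\ell_j$ and $\ell_j^\perp$ see
opposite fluxes of magnitude $\pi$, so that the flux lies in
$\mathfrak{su}_2$. The pairs $(a_j,\ell_j)$ are independent. Their
common law has a density $\mu$ with respect to the uniform probability
measure on $S\times\C\mathrm{P}^1$, and all that is assumed is
\begin{equation}\label{eq:kappa}
   \kappa^{-1}\le\mu\le\kappa
\end{equation}
for some constant $\kappa$. In particular, the law need not be invariant
under rotations of space or of color. The model has no small parameter.

Let $D$ be the massless Dirac operator in this field, and let $\cN(E)$
be the number of its eigenvalues in $[0,E]$.

\begin{thm}\label{thm:dos}
For every $\kappa\ge1$ and $\varepsilon>0$ there is $E_0>0$ such that
\[
   E^{8/7+\varepsilon}\;\le\;\frac1n\,\EE\,\cN(E)\;\le\;
   E^{8/7-\varepsilon}
   \qquad\text{whenever}\quad n^{-7/8+\varepsilon}\le E\le E_0\;.
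\]
\end{thm}

Since $E_0$ is independent of $n$, this covers the thermodynamic limit,
in which $n\to\infty$ before $E\to0$. It also reaches down almost to the
scale of the lowest level.

The second result concerns the Green function at zero energy. Let $1_x$
be the indicator function of the unit ball around $x$, and let
$\|\cdot\|_2$ be the Hilbert--Schmidt norm.

\begin{thm}\label{thm:green}
For every $\kappa\ge1$, $0<q<1$ and $\varepsilon>0$ there is $r_0$ such
that, for all $n$ and all points $x,y\in S$ at distance $r\ge r_0$,
\[
   r^{-q+q^2/2-\varepsilon}\;\le\;\EE\,\|1_x\,D^{-1}\,1_y\|_2^{2q}
   \;\le\; r^{-q+q^2/2+\varepsilon}\;.
\]
\end{thm}

Both theorems rest on a third, Theorem \ref{thm:coulomb}, which gives
the exponent of every multi-point moment of the locally averaged zero
mode. It says that the $s$-th power of the intensity has scaling
dimension $-s^2/4$ for all real $s$. This is the predicted parabolic law.

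We stress that these are statements about exponents, and that the proof
uses the value $\pi$ of the flux. Other fluxes, and the Gaussian white
noise of \cite{ntw}, are not covered.

The method is as follows. The color direction of the zero mode is the
rational map $w$ of lowest degree with $w(a_j)=\ell_j$ for $j\ge1$.
Instead of studying $w$ for given tubes, we study the tubes for given
$w$. They then form a determinantal Coulomb gas, and the logarithm of
the intensity is its electrostatic potential. Moving one particle of the
gas shifts the order of a moment by two, which yields all moments of
even order. Next, the moments have no zeros as functions of a complex
order, because the weight of the gas has positive curvature. This forces
their logarithm to be nearly quadratic.

Several ingredients have a history. Dirac operators with abelian flux
tubes are treated in \cite{gs,persson}. Jacobians on spaces of rational
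maps were computed in the study of instantons \cite{ffs}. Gaussian
fluctuations of determinantal Coulomb gases are known for weights that
are smooth on the macroscopic scale \cite{rv,ahm}; our weight is random
and varies on the scale of the particle spacing. The passage from a
zero-free region to Gaussian behavior is an idea in the tradition of Lee
and Yang, see \cite{lprs,ms}. We also use H\"ormander's method for the
$\bar\partial$-equation \cite{hor}, and we tame resonances by fractional
moments as in \cite{am}.

The model and its Green function are set up in Sect.\ \ref{sect:model}.
Sect.\ \ref{sect:gas} contains the reduction to a Coulomb gas. The
exponents of the zero mode are found in Sect.\ \ref{sect:zero}, and
Theorems \ref{thm:green} and \ref{thm:dos} are deduced in Sect.\
\ref{sect:dos}. In Sect.\ \ref{sect:phys} we compare with the physics
literature.

\section{Dirac fermions with random flux tubes}\label{sect:model}

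The sphere $S$ has diameter $L=\sqrt{n+1}$, where $n=2k+1$. We write
$d(x,y)$ for the chordal distance and put $\br{x,y}=1+d(x,y)$. The ball
$B(x,t)$ has area $\pi t^2$ for $t\le L$. Integrals over $S$ refer to
area, and $\Delta$ is the Laplacian of $S$.

Any point of $S$ is the origin of a stereographic coordinate $z$, in
which the metric is $\lambda^2|dz|^2$ and
\[
   \lambda(z)=(1+|z|^2/L^2)^{-1},\qquad
   d(z,z')=|z-z'|\,\lambda(z)^{1/2}\lambda(z')^{1/2}\;.
\]
Polynomials $F$ of degree at most $m$ are the holomorphic sections of
$\mathcal O(m)$, and the function $\lambda^m\|F\|^2$ does not depend on
the chart. For $u,v\in\C^2$ we write $u\wedge v=u_1v_2-u_2v_1$. Norms of
$2\times2$ matrices are Hilbert--Schmidt norms.

\subsection{The Dirac operator}

Outside the tubes the gauge field is flat, with holonomy $-1$ around
each tube. A spinor component is therefore a $\C^2$-valued function that
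changes sign around each $a_j$, just as the square root of
\[
   Q(z)=\prod\nolimits_{j=0}^n\lambda(a_j)^{1/2}(z-a_j)
\]
does. The direction of the flux enters through a boundary condition: the
component of positive chirality may diverge like $(z-a_j)^{-1/2}$, but
only along $\ell_j$.

To be precise, consider the functions $\lambda^{-1/2}Q^{-1/2}F$, where
$F$ is a smooth section of $\mathcal O(k)\otimes\C^2$ which is
holomorphic near each tube and satisfies $F(a_j)\in\ell_j$ for all $j$.
Let $Z$ be the closure in $L^2(S;\C^2)$ of the operator
$2\lambda^{-3/2}\,\partial_{\bar z}\,\lambda^{1/2}$ on these functions.
The Dirac operator is
\[
   D=\begin{pmatrix}0&Z^*\\ Z&0\end{pmatrix}.
\]

\subsection{The zero mode and the Green function}

In this subsection the positions are fixed and distinct, and all
statements hold for almost every choice of the lines. We first leave out
the tube $a_0$.

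\begin{lem}\label{lem:P}
Up to a scalar there is exactly one nonzero polynomial $P:\C\to\C^2$ of
degree at most $k$ with $P(a_j)\in\ell_j$ for $1\le j\le n$. The
rational map $w=[P]:S\to\C\mathrm P^1$ has degree exactly $k$.
\end{lem}
\begin{proof}
There are $2k+1$ linear conditions on $2k+2$ coefficients, so $P$
exists. If $[P]$ has degree $k-i$ with $i\ge1$, then all but at most $i$
of the lines are values of $[P]$. Such tuples of lines form a set of
dimension at most $2(k-i)+1+i<n$, which we discard. If $P'$ also meets
the conditions, then $P\wedge P'$ has degree at most $2k$ and has $2k+1$
zeros. It therefore vanishes, and $P'$ is a constant multiple of $P$.
\end{proof}

The central object of the paper is the function
\[
   h(z)=\lambda(z)^k\,\|P(z)\|^2\,\prod\nolimits_{j=1}^n d(z,a_j)^{-1}\;,
\]
which is defined up to a constant factor. The spinor
$\lambda^{-1/2}Q^{-1/2}P$ solves the Dirac equation at zero energy, with
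the boundary condition dropped at the single tube $a_0$. Its squared
length is $h/d(\cdot,a_0)$. We call $h$ the \emph{intensity of the zero
mode}.

Leaving out the tube $a_j$ instead of $a_0$ defines $P^{(j)}$ and
$h^{(j)}$. We put
\[
   X_j(y)=h^{(j)}(y)/h^{(j)}(a_j)\;,
\]
and let $\theta_j\in(0,1]$ be the squared sine of the angle between
$\ell_j$ and $P^{(j)}(a_j)$.

By a \emph{solution} we shall mean a function $\psi=Q^{-1/2}F$, where $F$
is a polynomial of degree at most $k+1$ with $F(a_j)\in\ell_j$ for
$0\le j\le n$. For two solutions $\psi\wedge\psi'$ is constant, since
$F\wedge F'$ is a constant multiple of $Q$.

\begin{prop}\label{prop:G}
The solutions form a two-dimensional space, with a basis
$\Psi=(\psi,\psi')$ of determinant one. Put
$T(x,y)=\Psi(x)\Psi(y)^{-1}$. Then $Z$ has a compact inverse $G$, with
kernel
\begin{equation}\label{eq:G}
   G(x,y)=\frac{T(x,y)}{2\pi(x-y)\lambda(x)^{1/2}\lambda(y)^{1/2}}\;,
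   \qquad \|G(x,y)\|=\frac{\|T(x,y)\|}{2\pi\,d(x,y)}\;.
\end{equation}
\end{prop}
\begin{proof}
By counting conditions, the dimension is at least two. As
$\theta_0\ne0$, no nonzero $F$ of degree at most $k$ meets all the
conditions. Thus $F$ is determined by its coefficient of $z^{k+1}$. The
dimension is therefore two, and we can choose $\Psi=Q^{-1/2}\mathbf F$
with $\det\mathbf F=Q$.

From $\mathbf F(x)\mathbf F(y)^{-1}=1+(\mathbf F(x)-\mathbf F(y))
\mathbf F(y)^{-1}$ we see that, on bounded sets of a chart, $\|G(x,y)\|$
is at most a constant times
\[
   |x-y|^{-1}+|(x-y)Q(x)|^{-1/2}+|Q(x)Q(y)|^{-1/2}\;.
\]
The first term is weakly singular and the others are square integrable,
so $G$ is compact.

Let $\phi=\lambda^{-1/2}Q^{-1/2}F$ lie in the initial domain of $Z$. The
range of $\mathbf F(a_j)$ is $\ell_j$. Hence $\mathbf F^{-1}F$ is smooth,
and it vanishes at infinity. The Cauchy--Pompeiu formula for it reads
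$GZ\phi=\phi$. Conversely, if $g$ is smooth and supported away from the
tubes and from infinity, then $Gg$ lies in the initial domain and
$ZGg=g$. By continuity the last identity holds for all $g\in L^2$, in
the sense of distributions off the tubes. So $G$ is injective and
$Z=G^{-1}$.
\end{proof}

Thus $\cN(E)$ is the number of singular values of $G$ that are at least
$1/E$. Since $\det T=1$, we also have $\|T(x,y)\|=\|T(y,x)\|$.

\begin{rem}
Let $\epsilon$ be the standard skew $2\times2$ matrix. Then
$T(x,y)\epsilon=\Psi(x)\epsilon\Psi(y)^{\mathrm t}$, so the operator
$G\epsilon$ is complex symmetric. This puts $D$ in the normal form of
class $C$I given in \cite[Sect.\ 6.1.4]{hhz}.
\end{rem}

At a tube, the Green function can be expressed through the zero mode.

\begin{lem}\label{lem:res}
For every $j$,
\begin{equation}\label{eq:res}
   \lim_{x\to a_j}d(x,a_j)\,\|T(x,y)\|^2=d(y,a_j)\,X_j(y)/\theta_j\;.
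\end{equation}
If $\sigma\le1$ and $B(a_j,\sigma)$ contains no other tube, then
\begin{equation}\label{eq:reslow}
   \int_{B(a_j,\sigma)}\|T(x,y)\|^2\,dx\;\ge\;c\,\sigma\,d(y,a_j)\,X_j(y)
\end{equation}
with an absolute constant $c>0$.
\end{lem}
\begin{proof}
The function $\psi_j=Q^{-1/2}(z-a_j)P^{(j)}$ is a solution. After
normalization, $\|\psi_j\|^2=d(\cdot,a_j)X_j$. For $v\in\C^2$ let
$\psi=T(\cdot,y)v$. We evaluate the constant $|\psi\wedge\psi_j|^2$ at
$a_j$ and at $y$, and get
\[
   \theta_j\lim_{x\to a_j}d(x,a_j)\|\psi(x)\|^2=|v\wedge\psi_j(y)|^2\;.
\]
Summing over an orthonormal basis gives \eqref{eq:res}. The squares of
the entries of $T(\cdot,y)$ are meromorphic, with at most simple poles
at the tubes. In the chart centered at $a_j$, the moduli of their
residues at $a_j$ add up to \eqref{eq:res}. The residue theorem on
circles around $a_j$ now gives \eqref{eq:reslow}.
\end{proof}

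\subsection{The mathematical model}

\begin{defn}
The flux tube model is the operator $D$ with independent pairs
$(a_j,\ell_j)$, $0\le j\le n$, whose common density $\mu$ satisfies
\eqref{eq:kappa}.
\end{defn}

From now on, constants $c,C>0$ may depend on $\kappa$ and on the
parameters fixed in a statement. They never depend on $n$, on $\mu$, or
on points of $S$. We always assume that $n$ exceeds such a constant.

The tubes have an intensity between two positive constants. Consider a
region whose complement occupies a fixed fraction of $S$. The law of the
tubes in it has a bounded density with respect to the Poisson process of
the same intensity. Indeed, this density is a ratio of two Poisson
probabilities, which Stirling's formula bounds. In estimating the
probability of a rare local event we may therefore treat disjoint
regions as independent.

Call a tube \emph{isolated} if the unit ball around it contains no other
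tube. By the last remark, a ball of radius $t\le L/2$ contains three
disjoint unit balls centered at isolated tubes, except with probability
$Ce^{-ct^2}$.

\section{Reduction to a Coulomb gas}\label{sect:gas}

This section and the next involve only the tubes $1,\dots,n$. We write
$\EE_w$ for the conditional expectation given the rational map $w$.

\subsection{The tubes given the zero mode}

\begin{prop}\label{prop:gas}
Given $w$, the points $a_1,\dots,a_n$ have a joint density proportional
to
\[
   \prod_{i<j}d(a_i,a_j)^2\;\prod_j
   \frac{\mu(a_j,w(a_j))}{\lambda(a_j)^{2k}\,\|P(a_j)\|^4}\;.
\]
\end{prop}
\begin{proof}
Fix the positions. The rational maps of degree $k$ form a complex
manifold of dimension $n$. By Lemma \ref{lem:P} and its proof, the
evaluation $w\mapsto(w(a_j))_j$ maps it injectively onto a set of full
measure in $(\C\mathrm P^1)^n$. We compute the Jacobian.

A tangent vector at $[P]$ is represented by a polynomial $\dot P$. It
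moves $w(a_j)$ with a speed proportional to
$|P\wedge\dot P|(a_j)/\|P(a_j)\|^2$. The linear map
$\dot P\mapsto P\wedge\dot P$ goes from the tangent space to the
polynomials of degree at most $n-1$, and it does not involve the
positions. The evaluation of these polynomials at the $a_j$ has the
Vandermonde determinant. The real Jacobian is therefore a function of
$P$ times $\prod_{i<j}|a_i-a_j|^2\prod_j\|P(a_j)\|^{-4}$. Multiplying by
the density of the tubes gives the claim.
\end{proof}

We use this in two ways. First, Andr\'eief's identity gives, for any
bounded complex function $f$,
\begin{equation}\label{eq:gram}
   \EE_w\prod_j e^{f(a_j)}=\frac{\det\Gamma_f}{\det\Gamma_0}\;,\qquad
   \Gamma_f(p,p')=\int\frac{p\,\bar p'}{\|P\|^4}\,e^f\,\mu(\cdot,w)\;.
\end{equation}
Here $\Gamma_f$ is a form on the polynomials of degree at most $2k$.

Second, we can move one particle. Given $w$ and the other points, the
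function $h_j=d(\cdot,a_j)\,h$ does not depend on $a_j$, and the density
of $a_j$ is proportional to $\mu(\cdot,w)h_j^{-2}$. Writing out both
sides as double integrals, we see that for any $H\ge0$, which may depend
on the other points,
\[
   \EE_w\int H(a_j,b)\,\frac{h_j(a_j)^2}{h_j(b)^2}\,db\;\le\;
   \kappa^2\,\EE_w\int H(a,a_j)\,da\;.
\]
Put $c_j=h_j(a_j)$. Let $\Phi=\prod_ie^{f(a_i)}$ with real $f$, and let
$\chi,\nu\ge0$ be functions on $S$. We take
$H(a,b)=\chi(a)\nu(b)d(a,b)^2e^{f(a)}\prod_{i\ne j}e^{f(a_i)}$ and sum
over $j$. The result is
\begin{multline}\label{eq:move}
   \EE_w\Big[\Phi\sum_j\chi(a_j)c_j^2\int\nu h^{-2}\Big]\\ \le\;
   \kappa^2\,\EE_w\Big[\Phi\sum_j\nu(a_j)\int\chi(a)\,d(a,a_j)^2\,
   e^{f(a)-f(a_j)}\,da\Big].
\end{multline}

\subsection{Control by nearby tubes}

To use \eqref{eq:move} we must know that the numbers $c_j$ are not all
small compared with $h$ near a given point. The reason is parity. A
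component of the zero mode changes sign around each tube, and this makes
the influence of distant tubes decay.

For an integer $K\ge3$ put $\omega(z,a)=d(z,a)^{-1}\br{z,a}^{-K}$.

\begin{lem}\label{lem:sample}
For every $K$ and $x\in S$ there is a function $\xi_x\ge1$ of
$a_1,\dots,a_n$, with $\EE\,\xi_x^p\le C_p$ for all $p$, which has the
following property. Let $A$ consist of $a_1,\dots,a_n$ and either no or
two further points, and write $|A|=2m+1$. For a $\C^2$-valued polynomial
$F$ of degree at most $m$ put
\[
   h_F=\lambda^m\|F\|^2\prod\nolimits_{a\in A}d(\cdot,a)^{-1},\qquad
   c_a=\lim_{z\to a}d(z,a)\,h_F(z)\;.
\]
Then $h_F(z)\le\xi_x\sum_{a\in A}c_a\,\omega(z,a)$ for all $z\in B(x,1)$.
\end{lem}
\begin{proof}
Use the chart centered at $x$. For a component $F_i\not\equiv0$ of $F$,
expand in partial fractions:
\[
   \phi(z):=F_i(z)^2\prod_{a\in A}\frac{\lambda(a)^{-1/2}}{z-a}
   =\sum_{a\in A}\frac{\gamma_a}{z-a}\;,\qquad
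   \Big|\frac{\gamma_a}{z-a}\Big|\le\frac{c_a}{d(z,a)}\;.
\]
Since $\lambda^{1/2}h_F$ is the sum of $|\phi|$ over the components, it
is enough to bound $\phi$. For $t=2^{-l}L\ge2$, $l=0,1,\dots$, let
$\phi_t$ be the part of the sum with $|a|>2t$, and put
\[
   M(t)=\max\nolimits_{|z|\le t}|\phi_t(z)|\;,\qquad
   c(t)=\sum\nolimits_{|a|\le2t}c_a\;.
\]
Let $\eta=1/(6K+12)$. Call $t$ \emph{regular} if each Euclidean disc of
radius $\eta t$ with center in $|z|\le t$ contains three disjoint unit
balls centered at isolated tubes. This fails with probability at most
$Ce^{-ct^2}$.

Let $t$ be regular, and take one of these discs. One of its three balls,
say $B(a,1)$, contains no point of $A$ other than $a$. On the boundary of
$B(a,1/2)$ we then have $|\phi-\phi_t|\le2c(t)$. Suppose that
$|\phi_t|>2c(t)$ on the closure of $B(a,1/2)$. By Rouch\'e's theorem
$\phi$ then has as many zeros as poles there. This is impossible, because
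$\phi$ has odd order at $a$ and even order at all other points of the
ball. So each disc contains a point where $|\phi_t|\le2c(t)$.

Put $u(s)=\max_{|z|\le s}|\phi_t|$. Cauchy's estimate for $\phi_t'$ gives
\[
   u(s)\le2c(t)+\tfrac12\,u(s+3\eta t)\qquad(s\le t-3\eta t)\;.
\]
We apply this $K+2$ times, starting at $s=t/2$, and add the terms with
$t<|a|\le2t$. This yields $M(t/2)\le Cc(t)+2^{-K-2}M(t)$.

Let $t_0$ be the smallest of our scales such that all larger ones are
regular. Iterating, and using $M(L)\le C\sum_ac_a$, we find
$M(t_0)\le Ct_0^{K+2}\sum_ac_a\br{x,a}^{-K-2}$. The terms with
$|a|\le2t_0$ are bounded directly. The lemma follows with
$\xi_x=Ct_0^{K+2}$, since $\PP(t_0\ge t)\le Ce^{-ct^2}$.
\end{proof}

\subsection{A recursion for the moments}

Let $\rho\ge2$. A \emph{$\rho$-average at $x$} is a probability density
$\nu\le C$ supported in $B(x,\rho)$. Fix $N$, and let $\nu_1,\dots,\nu_N$
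be $\rho$-averages at points $x_1,\dots,x_N$, which need not be distinct.
Put $r=\max\br{x_i,x_l}$. A vector $s\in\C^N$ is \emph{neutral} if
$\sum s_i=0$, and we write $|s|=\sum|s_i|$. For neutral $s$ define
\[
   \Phi_s=\exp\sum_is_i\int\nu_i\log h\;,\qquad
   \cE(s)=-\frac12\sum_{i<l}s_is_l\log\br{x_i,x_l}\;.
\]
Then $\Phi_s$ does not depend on the normalization of $P$, and
$|\cE(s)|\le\frac14|s|^2\log r$. Up to a factor that depends only on $w$,
$\Phi_s$ equals $\prod_je^{f_s(a_j)}$, where
\begin{equation}\label{eq:f}
   f_s(z)=-\sum_is_i\int\nu_i(b)\log d(z,b)\,db
   =-\sum_is_i\log\br{z,x_i}+O(|s|\log\rho)\;.
\end{equation}

\begin{lem}\label{lem:rec}
For every $M$ there are a constant $C_M$ and a function $\zeta\ge1$ of
the positions, with $\|\zeta\|_{L^p}\le C_p\,\rho^{C_M}$ for all $p$, such
that the following holds. If $s$ is real and neutral, $|s|\le M$, and
$v=2(e_i-e_l)$, where $i=l$ is allowed, then
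\begin{equation}\label{eq:rec0}
   \EE_w\Big[\zeta^{-1}\Phi_s\Big(\int\nu_ih\Big)^2\int\nu_lh^{-2}\Big]
   \le e^{\cE(s+v)-\cE(s)}\,\EE_w[\zeta\Phi_s]\;.
\end{equation}
In particular, by Jensen's inequality,
\begin{equation}\label{eq:rec}
   \EE_w[\zeta^{-1}\Phi_{s+v}]\le e^{\cE(s+v)-\cE(s)}\,\EE_w[\zeta\Phi_s]\;.
\end{equation}
\end{lem}
\begin{proof}
Take $K\ge M+5$ and $\chi=\br{\cdot,x_i}^{-K}$. Cover $B(x_i,\rho)$ by
$C\rho^2$ unit balls. Lemma \ref{lem:sample} for $F=P$ and the
Cauchy--Schwarz inequality give
\[
   \Big(\int\nu_ih\Big)^2\le\zeta\sum_j\chi(a_j)c_j^2\;,
\]
provided that $\zeta\ge\rho^{C}(\max\xi_x)^2\sum_j\chi(a_j)$, the maximum
being over the centers of the cover.

Now apply \eqref{eq:move} with $\nu=\nu_l$ and $f=f_s$. If $a_j$ lies in
$B(x_l,\rho)$, then by \eqref{eq:f}
\[
   d(a,a_j)^2e^{f_s(a)-f_s(a_j)}\le\rho^{C}\br{a,x_i}^{M+2}\,
   \br{x_i,x_l}^2e^{f_s(x_i)-f_s(x_l)}\;.
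\]
Expanding the quadratic form $\cE$ shows that
\[
   2\log\br{x_i,x_l}+f_s(x_i)-f_s(x_l)=\cE(s+v)-\cE(s)+O(\log\rho)\;.
\]
The integral over $a$ in \eqref{eq:move} converges uniformly in $n$ by
the choice of $K$. So \eqref{eq:rec0} holds if $\zeta$ also exceeds
$\rho^C$ times the number of tubes in $B(x_l,\rho)$. The sum of these
lower bounds over $i$ and $l$ has the required moments.
\end{proof}

\begin{lem}\label{lem:apriori}
For real neutral $s$ with $|s|\le M$ we have $\EE\,\Phi_s\le(\rho r)^C$.
\end{lem}
\begin{proof}
By H\"older's inequality it suffices to treat $s=\sigma(e_i-e_l)$ with
$\sigma\ge0$, and we write $\Phi_\sigma$. The case $\sigma=0$ is trivial.
For $\frac12\le\alpha<1$, H\"older's inequality and \eqref{eq:rec} give
\[
   (\EE\,\Phi_{\alpha(\alpha\sigma+2)})^{1/\alpha}
   \le\rho^C\,\EE[\zeta^{-1}\Phi_{\alpha\sigma+2}]
   \le(\rho r)^C\,\EE[\zeta\Phi_{\alpha\sigma}]
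   \le(\rho r)^{C}(\EE\,\Phi_\sigma)^\alpha\;.
\]
For $\alpha$ close to one this carries the bound from $\sigma$ to
$[0,\sigma+1]$.
\end{proof}

\section{Exponents: the zero mode}\label{sect:zero}

\subsection{Statement of the main result}

Let $U(x)$, $h_+(x)$ and $h_-(x)^{-2}$ be the mean values over $B(x,1)$ of
$\log h$, $h$ and $h^{-2}$, respectively. By Jensen's inequality
\[
   h_-(x)\le e^{U(x)}\le h_+(x)\;.
\]
The ratio $\Xi(x)=h_+(x)/h_-(x)\ge1$ measures the variation of $h$ on the
microscopic scale.

\begin{thm}\label{thm:coulomb}
Fix $N$, $s_0$, $\varepsilon>0$ and $0\le p<2$. Let $x_1,\dots,x_N\in S$
and $r=\max\br{x_i,x_l}$. For real neutral $s$ with $|s|\le s_0$ put
$\Phi_s=\exp\sum_is_iU(x_i)$. Then
\[
   C^{-1}r^{-\varepsilon}\prod_{i<l}\br{x_i,x_l}^{-s_is_l/2}\;\le\;
   \EE\big[\Phi_s\,\Xi(x_1)^p\big]\;\le\;
   Cr^{\varepsilon}\prod_{i<l}\br{x_i,x_l}^{-s_is_l/2}\;.
\]
\end{thm}

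The recursion \eqref{eq:rec} alone cannot prove this. It is compatible
with a periodic correction to $\cE(s)$, which would be present if the
particles of the gas were pinned by their weight. The next two
subsections exclude that possibility.

\subsection{Curvature of the weight}

We identify $\C\mathrm P^1$ with the unit sphere of $\mathbb R^3$, and
let $\beta\ge0$ be the Jacobian of $w$. Then $|\nabla w|^2=2\beta$ and
\begin{equation}\label{eq:beta}
   \beta=\Delta\log\|P\|^2\;,\qquad
   \Delta\log h=\beta+2L^{-2}-2\pi\sum\nolimits_j\delta_{a_j}\;.
\end{equation}
We show that $\beta$ is not concentrated on a set of tiny area. If it
were, nearly every tube would need its own sheet of the covering $w$,
whereas there is only one sheet for every two tubes.

\begin{lem}\label{lem:curv}
For $x\in S$ and $1\le t\le L/10$,
\[
   \PP\Big(\int_{B(x,2t)}\min(\beta,1)<t^{-10}\Big)\le Ce^{-ct}\;.
\]
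\end{lem}
\begin{proof}
We may assume that $t$ is large. Let $0\le\chi_t\le1$ be a smooth radial
cutoff, equal to one on $B(x,t/2)$ and supported in $B(x,t)$, with
$|\nabla\chi_t|\le C/t$ and $|\Delta\chi_t|\le C/t^2$. Then
$\Delta\chi_t$ is a bounded multiple of a difference of two $t$-averages
at $x$. By \eqref{eq:beta}, Lemma \ref{lem:apriori} and Markov's
inequality,
\begin{equation}\label{eq:neutral}
   \int\chi\beta\le2\pi\sum\nolimits_j\chi(a_j)+t\qquad
   \text{for }\chi=\chi_t\text{ and }\chi=\chi_{4t}\;,
\end{equation}
except with probability $Ce^{-ct}$. With the same kind of exception the
tubes have the following properties.
\begin{itemize}
\item At least $ct^2$ lie in $B(x,t/2)$, and at most $Ct^2$ lie in
$B(x,4t)$.
\item Of those in $B(x,t)$, at most $t$ are within distance $2/t$ of
another tube.
\item Of those in $B(x,t)$, at most $t$ have their lines in any one cap
of radius $C/t$.
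\end{itemize}
Indeed, the count in the second item has a bounded exponential moment.
So has the count for each cap in the third, and $O(t^2)$ caps of twice
the radius suffice.

Assume all this, and suppose that $\int_{B(x,2t)}\min(\beta,1)<t^{-10}$.
By \eqref{eq:neutral} we have $\int_{B(x,2t)}\beta\le Ct^2$. The
Cauchy--Schwarz inequality on the sets $\{\beta\le1\}$ and $\{\beta>1\}$,
and then the Poincar\'e inequality, give
\[
   \int_{B(x,2t)}|\nabla w|\le Ct^{-4}\;,\qquad
   \int_{B(x,2t)}|w-\bar w|\le Ct^{-3}
\]
for some $\bar w\in\mathbb R^3$. Around each tube in $B(x,t)$ we can thus
choose a circle, of radius between $1/(2t)$ and $1/t$, along which the
integral of $|\nabla w|+t|w-\bar w|$ is at most $C/t$. It follows that
$w$ maps all these circles into one cap $\Omega$ of radius $C/t$.

Suppose that $\ell_j=w(a_j)$ is not in $\Omega$. The number of preimages
in the disc around $a_j$ is constant on the complement of $\Omega$, and
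it is positive at $\ell_j$. So the disc covers this complement, and the
integral of $\beta$ over the disc is at least $3\pi$. After discarding at
most $2t$ tubes, all the discs are of this kind and are disjoint. Hence
$\int\chi_t\beta\ge3\pi\sum_j\chi_t(a_j)-Ct$. With \eqref{eq:neutral}
this gives $\sum_j\chi_t(a_j)\le Ct$, contrary to the first item.
\end{proof}

\subsection{Absence of complex zeros}

Fix $M$ and $0<\eta<\frac12$. Let $r=\max\br{x_i,x_l}$ be large, put
$\rho=r^\eta$, and choose smooth $\rho$-averages $\nu_i\le C\rho^{-2}$ at
the $x_i$. Denote the corresponding functional by $\Phi_s^\rho$, and put
\[
   \cZ(s)=\EE_w\,\Phi^\rho_s\;.
\]
This is an entire function of the neutral vector $s$. We call an event
\emph{negligible} if its probability is $O(r^{-A})$ for every $A$.

\begin{lem}\label{lem:zeros}
Outside a negligible event, $\cZ(s)\ne0$ for all complex neutral $s$
with $|s|\le M$.
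\end{lem}
\begin{proof}
Put $R(z)=\rho+\min_id(z,x_i)$. Cover $S$, with bounded overlap, by
balls $B(z,2t)$ with $t=R(z)^{1/14}$. By Lemma \ref{lem:curv}, outside a
negligible event the function $b=\min(\beta,1)$ has integral at least
$t^{-10}$ over each of them. Let $u$ be a real function with mean
$\bar u$ on such a ball. By the Poincar\'e inequality on the ball,
\[
   t^{-10}\bar u^2\le2\int bu^2+2\int(u-\bar u)^2
   \le Ct^2\int(|\nabla u|^2+\beta u^2)\;.
\]
Hence $\int u^2\le Ct^{14}\int(|\nabla u|^2+\beta u^2)$ there. Summing
over the cover gives
\begin{equation}\label{eq:hardy}
   \int_Su^2/R\le C\int_S(|\nabla u|^2+\beta u^2)\;.
\end{equation}

Write $f_s=f+\mathrm ig$ with real $f$ and $g$. From \eqref{eq:f} and
neutrality, $|\nabla g|\le C/R$ and $|\Delta f|\le C/R^2$. Equip the line
bundle $\mathcal O(2k)$ with the smooth metric $\|P\|^{-4}e^f$. For a
$(0,1)$-form $\alpha$ with values in this bundle, the Weitzenb\"ock
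formula reads
\[
   \|\bar\partial^*\alpha\|^2=c\int\Big(|\nabla\alpha|^2+
   \big(\beta-\tfrac12\Delta f+K_S\big)|\alpha|^2\Big)\;,
\]
where $K_S>0$ is the Gauss curvature. We use
$|\nabla\alpha|\ge|\nabla|\alpha||$ and \eqref{eq:hardy}. As $R\ge\rho$ is
large, the term with $\Delta f$ is absorbed, and
$\|\bar\partial^*\alpha\|^2\ge c\int|\alpha|^2/R$.

The component of a smooth section $\phi$ orthogonal to the holomorphic
sections has the form $\bar\partial^*\alpha$, and
$\|\bar\partial^*\alpha\|^2\le\int|\alpha||\bar\partial\phi|$. Therefore
the squared distance from $\phi$ to the holomorphic sections is at most
$C\int R|\bar\partial\phi|^2$. For $\phi=e^{\mathrm ig}p$, with $p$ a
polynomial of degree at most $2k$, this is at most $C\|p\|^2/\rho$. By
\eqref{eq:kappa} the same holds, with another constant, if the factor
$\mu(\cdot,w)$ is included in the norm.

If $\cZ(s)=0$, then by \eqref{eq:gram} there is $p\ne0$ such that
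$e^{\mathrm ig}p$ is orthogonal to all holomorphic sections in the latter
norm. Its distance from them is then $\|p\|$. For large $\rho$ this is a
contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:coulomb}}

We begin with $p=0$. For bounded $r$ the claim follows from Lemma
\ref{lem:apriori} and $\EE\Phi_s\,\EE\Phi_{-s}\ge1$. So let $r$ be large.
Take for $M$ a large multiple of four, and then $\eta$ small.

\smallskip\noindent\emph{1) Even orders.} ---
Put $\hat\cZ(s)=e^{-\cE(s)}\cZ(s)$. Let $\Lambda$ be the finite set of
neutral $s\in(2\mathbb Z)^N$ with $|s|\le M$. With $\zeta$ from Lemma
\ref{lem:rec} and $\tau=\rho^{C_M+1}$, the event $\zeta>\tau$ is
negligible. Fix a large number $A$. By Lemma \ref{lem:apriori} and the
inequalities of Cauchy--Schwarz and Markov,
\[
   e^{-\cE(s)}\,\EE_w[\zeta\,\Phi_s^\rho\,1_{\zeta>\tau}]\le r^{-A}
   \qquad(s\in\Lambda)
\]
outside a negligible event. There \eqref{eq:rec} gives
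\[
   \hat\cZ(s+v)\le\tau^2\hat\cZ(s)+2\tau r^{-A}
\]
whenever $s,s+v\in\Lambda$ and $v=2(e_i-e_l)$. Each point of $\Lambda$ is
joined to $0$ by at most $M$ such steps, and they can be taken in either
direction. Since $\hat\cZ(0)=1$, we conclude that
\begin{equation}\label{eq:even}
   |\log\cZ(s)-\cE(s)|\le C'_M\,\eta\log r\qquad(s\in\Lambda)\;,
\end{equation}
with $C_M'$ independent of $\eta$.

\smallskip\noindent\emph{2) All orders.} ---
Discard also the event of Lemma \ref{lem:zeros}. Then $\log\cZ$ is
holomorphic for $|s|\le M$ and vanishes at $0$. On real vectors it is
convex, and each real neutral $s$ with $|s|\le M$ is a convex
combination of the points $\frac M2(e_i-e_l)\in\Lambda$. So for small
$\eta$,
\[
   \mathrm{Re}\log\cZ(s)\le\log\cZ(\mathrm{Re}\,s)\le M^2\log r
   \qquad(|s|\le M)\;.
\]
By the Borel--Carath\'eodory inequality on complex lines, the term of
degree $m$ in the Taylor series is at most $2M^2(|s|/M)^m\log r$ in
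modulus. For $|s|\le M/2$, the function $\log\cZ$ thus differs from its
Taylor polynomial of degree two by at most $4|s|^3M^{-1}\log r$.

A polynomial of degree two on the neutral vectors is determined by its
values at the points of $\Lambda$ with $|s|\le8$. Comparing with
\eqref{eq:even} at these points, we obtain
\[
   |\log\cZ(s)-\cE(s)|\le C\,(M^{-1}+C'_M\eta)\log r\qquad(|s|\le2s_0)\;,
\]
where $C$ depends only on $N$ and $s_0$. By Lemma \ref{lem:apriori} the
discarded events contribute less than any power of $r^{-1}$ to
$\EE\,\Phi_s^\rho$. Hence, given $\varepsilon'>0$, for every sufficiently
small $\eta$ and all large $r$,
\begin{equation}\label{eq:smooth}
   |\log\EE\,\Phi^\rho_s-\cE(s)|\le\varepsilon'\log r
   \qquad(s\text{ real},\ |s|\le2s_0)\;.
\end{equation}

\smallskip\noindent\emph{3) The microscopic scale.} ---
The ratio $\Phi_s/\Phi_s^\rho$ is a product of $N$ factors, each of which
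involves two $\rho$-averages at the same point. By Lemma
\ref{lem:apriori}, each of its positive or negative moments is bounded by
a power of $\rho$. For $\frac12\le\alpha<1$, H\"older's inequality gives
\[
   \EE\,\Phi_s\le\rho^{C_\alpha}(\EE\,\Phi^\rho_{s/\alpha})^\alpha\;,\qquad
   \EE\,\Phi^\rho_{\alpha s}\le\rho^{C_\alpha}(\EE\,\Phi_s)^\alpha\;.
\]
Choose $\alpha$ close to one, and then $\varepsilon'$ and $\eta$ small. As
$\cE$ is quadratic and $O(\log r)$, the case $p=0$ follows from
\eqref{eq:smooth}.

For $p>0$ only the upper bound needs proof. We apply \eqref{eq:rec0} to
the averages over unit balls, with $i=l=1$ and $\rho=2$. If
$2\alpha\ge p$, then
\[
   \EE[\Phi_s\Xi(x_1)^p]\le
   C\,\EE[\zeta^{-1}\Phi_{s/\alpha}\Xi(x_1)^2]^\alpha\le
   C\,\EE[\zeta\Phi_{s/\alpha}]^\alpha\le
   C\,(\EE\,\Phi_{s/\alpha^2})^{\alpha^2}\;.
\]
Taking $\alpha$ close to one completes the proof. \qed

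\section{Exponents: the Green function and the density of states}
\label{sect:dos}

We now restore the tube $a_0$. The symbol $h$ keeps its meaning, and
each $h^{(j)}$ has the same law as $h$.

\subsection{The Green function}

For a unit vector $v$, the function $\|T(\cdot,y)v\|^2/d(\cdot,y)$ is of
the form $h_F$ in Lemma \ref{lem:sample}, with $A=\{a_0,\dots,a_n,y\}$ and
$c_y=1$. We sum over an orthonormal basis and use \eqref{eq:res}. This
gives, for $z\in B(x,1)$,
\begin{equation}\label{eq:Tbound}
   \frac{\|T(z,y)\|^2}{d(z,y)}\le\xi_x\big(2\omega(z,y)+\Theta(z,y)\big)\;,
   \qquad\Theta(z,y)=\sum_{j=0}^n\omega(z,a_j)\frac{X_j(y)}{\theta_j}\;.
\end{equation}

\begin{lem}\label{lem:transfer}
Let $0<q<1$ and $K\ge10/q$. Let $A\subset S$, and let $H\ge0$ be a
nonrandom function on $B(x,1)\times S$ with $\int H(z,y)\,dz\le1_A(y)$.
Then
\[
   \EE\Big(\iint H\,\Theta\Big)^q\le C\sup_{x'\in S}\;\br{x,x'}^{-5}\,
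   \EE\Big(\frac1{h_-(x')}\int_Ah\Big)^q\;.
\]
\end{lem}
\begin{proof}
The $q$-th power of a sum is at most the sum of the $q$-th powers. The
$j$-th tube is independent of $P^{(j)}$, and for a uniformly distributed
line $\ell_j$ the variable $\theta_j$ is uniform on $[0,1]$. By
\eqref{eq:kappa} the left-hand side is therefore at most
\[
   C\,\EE\int_Sh(a)^{-q}\,V(a)^q\,da\;,\qquad
   V(a)=\iint H(z,y)\,\omega(z,a)\,h(y)\,dz\,dy\;.
\]
Put $p=\max(1,2q/(2-q))$. As $p<2$, Minkowski's inequality bounds the
$L^p$-norm of $V$ on $B(x',1)$ by $C\br{x,x'}^{-K}\int_Ah$. By H\"older's
inequality, the integral of $h^{-q}V^q$ over this ball is at most
$Ch_-(x')^{-q}$ times the $q$-th power of that norm. Now sum over a cover
of $S$ by unit balls.
\end{proof}

By Theorem \ref{thm:coulomb} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:ratio}
   \EE\Big(\frac{h_+(y)}{h_-(x)}\Big)^q\le
   \EE\big[e^{q(U(y)-U(x))}\,\Xi(x)^q\,\Xi(y)^q\big]
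   \le C\br{x,y}^{q^2/2+\varepsilon}
\end{equation}
for $q<1$. Factors with bounded moments of all orders, such as $\xi_x$,
can be removed by H\"older's inequality at the cost of increasing $q$
slightly. Thus \eqref{eq:G}, \eqref{eq:Tbound}, Lemma \ref{lem:transfer}
and \eqref{eq:ratio} give, for all $x,y$ and $0<q<1$,
\begin{equation}\label{eq:Gup}
   \EE\Big(\int_{B(x,1)}\int_{B(y,1)}d(z,z')\,\|G(z,z')\|^2\,dz'\,dz\Big)^q
   \le C\br{x,y}^{q^2/2+\varepsilon}\;.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:green}]
We have $\|1_xD^{-1}1_y\|_2^2=2\|1_xG1_y\|_2^2$, so the upper bound is
contained in \eqref{eq:Gup}.

For the lower bound, let $a_j$ be any tube in $B(x,1/2)$, and let
$\sigma_j$ be the smaller of $1/2$ and its distance from the other tubes.
By \eqref{eq:reslow},
\[
   \|1_xG1_y\|_2^2\ge c\,r^{-1}\sigma_j\int_{B(y,1)}X_j\;.
\]
Take $q$-th powers and average over these tubes. Let $m$ be one plus the
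number of the points $a_1,\dots,a_n$ in $B(x,1)$. Since the tubes are
exchangeable,
\[
   \EE\|1_xG1_y\|_2^{2q}\ge c\,r^{-q}\,\EE\Big[\frac{h_+(y)^q}m
   \int_{B(x,1/2)}\frac{\sigma(a)^q}{h(a)^q}\,da\Big]\;,
\]
where $\sigma(a)$ is the value of $\sigma_0$ when $a_0=a$. On at least
half of $B(x,1/2)$ we have both $\sigma(a)\ge1/(4\sqrt m)$ and
$h(a)\le16h_+(x)$. With $\Phi=e^{q(U(y)-U(x))}$, the last expectation is
thus at least
\[
   c\,\EE\big[\Phi\,m^{-2}\,\Xi(x)^{-q}\big]\ge
   c\,(\EE\,\Phi)^2\big/\,\EE\big[\Phi\,m^2\,\Xi(x)^q\big]\;.
\]
All moments of $m$ are bounded. By Theorem \ref{thm:coulomb}, this is at
least $cr^{q^2/2-\varepsilon}$.
\end{proof}

\subsection{The density of states: upper bound}\label{sect:upper}

Between two separated regions the Green function has nearly finite rank.

\begin{lem}\label{lem:rank}
Let $A'\subset B(y_0,t)$, let $A$ be disjoint from $B(y_0,2t)$, and put
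$G'=1_AG1_{A'}$. For each $m\ge0$ there is an operator of rank at most
$2m$ within Hilbert--Schmidt distance $2^{-m}\|G'\|_2$ of $G'$. In
particular, $\|G'\|\ge\frac12\|G'\|_2$.
\end{lem}
\begin{proof}
In the chart centered at $y_0$ we have $|y/x|\le\frac12$ on $A\times A'$.
By \eqref{eq:G} the kernel $(1-(y/x)^m)G(x,y)$ has rank at most $2m$. For
$m=1$ this gives $\|G'\|_2^2\le2\|G'\|^2+\frac14\|G'\|_2^2$.
\end{proof}

For the scales $t=2^{-l}L$, $l\ge0$, choose nested partitions of $S$ into
cells of diameter at most $t$ and area at least $ct^2$. (One may project
dyadic squares from the faces of a cube.) A \emph{block} is a maximal
product $b=A\times A'$ of two cells of the same scale $t$ whose distance
is at least $2t$. The blocks partition $S\times S$ off the diagonal. On a
block of scale $t$ the distance lies between $2t$ and $8t$, and each cell
occurs in a bounded number of blocks. Let $g_b$ be the Hilbert--Schmidt
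norm of $G_b=1_AG1_{A'}$.

Fix a small $\delta>0$, let $0<E\le1$, and put
$\tau_t=cE^{-1}\min(t,1/t)^\delta$. From each $G_b$ of scale $t$ remove
the part that belongs to singular values above $\tau_t$. What remains of
$G$ has norm at most $C\sum_t\tau_t$, which is less than $1/E$ if $c$ is
small. So $\cN(E)$ is at most the total rank removed. By Lemma
\ref{lem:rank},
\begin{equation}\label{eq:count}
   \cN(E)\le C\sum\nolimits_b1_{g_b>\tau_t}\,\log(1+g_b/\tau_t)\;.
\end{equation}

Consider first the scales $t>1/100$. A block is covered by $Ct^4$
products of unit balls. By \eqref{eq:Gup}, if $q$ is close enough to one,
\[
   \EE\,g_b^{2q}\le Ct^{4-q+q^2/2+\delta}\le Ct^{2q(7/4+\delta)}\;.
\]
Put $\gamma=7/4+2\delta$. There are at most $Cn/t^2$ blocks of scale $t$.
By Jensen's inequality, and since $2q\gamma>2$, the expected contribution
of these scales to \eqref{eq:count} is at most
\[
   Cn\sum\nolimits_tt^{-2}\log\big(1+C(Et^\gamma)^{2q}\big)
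   \le Cn\,E^{2/\gamma}\;.
\]

Now let $t\le1/100$. Sort the blocks into $Cn$ groups of at most
$Ct^{-2}$, each group lying in some $B(x,1)\times B(x,2)$. By
\eqref{eq:Tbound}, $g_b^2\le u_b+v_b$ with
\[
   u_b=C\xi_x\,t^2\;,\qquad v_b=C\xi_x\,t^{-1}\iint_b\Theta\;.
\]
The term of $b$ in \eqref{eq:count} is at most
$C(u_b/\tau_t^2)^2+C(v_b/\tau_t^2)^q$. Within a group,
$\EE\sum u_b^2\le Ct^2$. Next apply Lemma \ref{lem:transfer} with
$H(z,y)=ct^{-2}1_{d(z,y)\le8t}$ and $A=B(x,2)$. Together with
\eqref{eq:ratio} it gives
\[
   \EE\sum v_b^q\le Ct^{-2(1-q)}\,\EE\Big(\sum v_b\Big)^q\le Ct^{3q-2}\;.
\]
The sum over the small scales converges, and their expected contribution
is at most $CnE^{2q}$. As $\delta$ was arbitrary, we have shown that for
every $\varepsilon>0$
\begin{equation}\label{eq:upper}
   \EE\,\cN(E)\le Cn\,E^{8/7-\varepsilon}\qquad(0<E\le1)\;.
\end{equation}

\subsection{The density of states: lower bound}

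We must show that blocks of size $r$ often have a norm close to
$r^{7/4}$. Theorem \ref{thm:green} does not imply this, as its moments
might come from rare blocks. Theorem \ref{thm:coulomb} controls only one
solution, while $T$ involves two. The following inequality bridges the
gap.

Fix a solution $\psi\ne0$. For sets $A,A'$ of positive area put
\[
   I(A)=\int_A\|\psi\|^2,\qquad J(A,A')=\int_A\int_{A'}\|T\|^2,\qquad
   \varrho(A,A')^2=\frac{J(A,A')}{I(A)I(A')}\;.
\]

\begin{lem}\label{lem:triangle}
The function $\varrho$ satisfies the triangle inequality.
\end{lem}
\begin{proof}
Take a solution $\psi'$ with $\psi\wedge\psi'=1$. At each point write
$\psi'=\gamma\psi+\psi^\perp$ with $\psi^\perp$ orthogonal to $\psi$, so
that $\|\psi^\perp\|=1/\|\psi\|$. Up to a constant unitary factor,
$T(x,y)$ equals $\psi(x)\psi'(y)^{\mathrm t}-\psi'(x)\psi(y)^{\mathrm t}$.
Hence
\[
   \frac{\|T(x,y)\|^2}{\|\psi(x)\|^2\|\psi(y)\|^2}
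   =|\gamma(x)-\gamma(y)|^2+\|\psi(x)\|^{-4}+\|\psi(y)\|^{-4}\;.
\]
The square root of the right-hand side satisfies the triangle
inequality. Now apply Minkowski's inequality for the product of the
probability measures $1_A\|\psi\|^2/I(A)$.
\end{proof}

\begin{prop}\label{prop:block}
Let $\delta>0$ be small, and let $r$ be large with $r\le cL$. Let $B$ and
$B'$ be the balls of radius $t=r^{1-8\delta}$ around two points $x,x'$ at
distance $r$. Then
\[
   \PP\big(\|1_BG1_{B'}\|\ge r^{7/4-21\delta}\big)\ge r^{-\delta}\;.
\]
\end{prop}
\begin{proof}
Fix an integer $N\ge100/\delta^2$. Choose $N$ points of $B(x,t/2)$ with
mutual distances at least $t/(2N)$, and let $\bar U$ be the mean of $U$
over them. Put
\[
   Y=e^{-\bar U}\int_{B(x,t/2)}e^U\;\le\;e^{-\bar U}\int_Bh\;.
\]
Define $\bar U'$ and $Y'$ in the same way at $x'$.

\smallskip\noindent\emph{1) An event of moderate probability.} ---
We compute moments with Theorem \ref{thm:coulomb}. The charges in $B$ are
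neutral, and so are those in $B'$. The cross terms in $\cE$ are therefore
bounded.

A unit charge at $z\in B$, with charges $-1/N$ at the chosen points,
gives $e^\cE\le Ct^{1/4+1/(4N)}$. The reverse inequality holds, with
another constant, for most $z$. Unit charges at $z$ and $z'$, with
charges $-2/N$ at the chosen points, give
$e^\cE\le Ct^{1+1/N}\br{z,z'}^{-1/2}$. By integration,
\begin{equation}\label{eq:first}
   \EE\Big[e^{-\bar U}\int_Bh\Big]\le t^{9/4+1/(4N)+o(1)}\;,
\end{equation}
\[
   \EE[YY']\ge t^{9/2+1/(2N)-o(1)}\;,\qquad
   \EE[(YY')^2]\le t^{9+2/N+o(1)}\;.
\]
By the Paley--Zygmund inequality, $YY'\ge t^{9/2}$ with probability at
least $r^{-2/N}$. Independently of this, $d(a_0,x)\ge4r$ with probability
at least $1/2$.

\smallskip\noindent\emph{2) Events of high probability.} ---
Let $b,b'$ be the balls of radius $\log r$ around $x,x'$. We claim that
each of the following fails with probability at most $r^{-\delta^2/20}$:
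\begin{itemize}
\item[(a)] $Y$ and $Y'$ are at most $t^{9/4}r^\delta$;
\item[(b)] $e^{\bar U'}$, $\int_bh$ and $\int_{b'}h$ are within a factor
$r^\delta$ of $e^{\bar U}$;
\item[(c)] $J(b,B)$ and $J(b',B')$ are at most $t^{13/4}r^\delta$;
\item[(d)] $J(b,b')\ge r^{1-\delta}$.
\end{itemize}

For (a) use \eqref{eq:first} and Markov's inequality. For (b), cover $b$
and $b'$ by unit balls and recall that $|\cE(s)|\le\frac14|s|^2\log r$.
By Theorem \ref{thm:coulomb}, the moments of order $\pm q$ of the ratios
in (b) are at most $r^{q^2+o(1)}$. Take $q=\delta/2$.

For (c) let $q\le1/2$. By H\"older's inequality, \eqref{eq:first} and
Theorem \ref{thm:coulomb}, for every $z\in S$
\begin{align*}
   \EE\Big(\frac1{h_-(z)}\int_Bh\Big)^q
   &\le\Big(\EE\,e^{-\bar U}\!\int_Bh\Big)^q\,
   \Big(\EE\big(e^{\bar U}/h_-(z)\big)^{q/(1-q)}\Big)^{1-q}\\
   &\le\br{x,z}\;t^{9q/4+q/(4N)+2q^2+o(1)}\;.
\end{align*}
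Insert this in Lemma \ref{lem:transfer} with $A=B$, and use
\eqref{eq:Tbound} with $d\le2t$. It follows that (c) fails with
probability at most $r^{-q\delta+q/(4N)+2q^2+o(1)}$. Take $q=\delta/8$.

For (d), outside a negligible event $b$ contains a unit ball centered at
an isolated tube $a_j$. Then $J(b,b')\ge cr\int_{b'}X_j$ by
\eqref{eq:reslow}. The expected number of tubes in $b$ with
$\int_{b'}X_j\le Cr^{-\delta}$ is at most
\[
   Cr^{-q\delta}\;\EE\Big[e^{-qU(x')}\int_bh^q\Big]
   \le r^{-q\delta+q^2+o(1)}\;.
\]
Take $q=\delta/2$. This proves the claim.

\smallskip\noindent\emph{3) Conclusion.} ---
By the choice of $N$, the events of steps 1 and 2 hold together with
probability at least $r^{-\delta}$. Assume that they do. Let $\psi$ be
the solution $Q^{-1/2}(z-a_0)P$, whose squared length is proportional to
$d(\cdot,a_0)h$. As $d(a_0,x)\ge4r$, we can normalize it so that
$\|\psi\|^2$ is comparable to $e^{-\bar U}h$ on $B(x,2r)$.

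Up to constant factors, $I(b)$ and $I(b')$ then lie between $r^{-\delta}$
and $r^\delta$, and
\[
   I(B),\,I(B')\ge t^{9/4}r^{-2\delta}\;,\qquad
   I(B)I(B')\ge t^{9/2}r^{-\delta}\;.
\]
Hence $\varrho(b,b')^2\ge cr^{1-3\delta}$, while $\varrho(b,B)^2$ and
$\varrho(b',B')^2$ are at most $Ctr^{4\delta}=Cr^{1-4\delta}$. Lemma
\ref{lem:triangle} gives $\varrho(B,B')^2\ge cr^{1-3\delta}$, and so
$J(B,B')\ge cr^{11/2-40\delta}$. By \eqref{eq:G} and Lemma \ref{lem:rank},
\[
   \|1_BG1_{B'}\|\ge c\,r^{-1}J(B,B')^{1/2}\ge c\,r^{7/4-20\delta}\;.
   \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dos}]
The upper bound follows from \eqref{eq:upper}. For the lower bound, take
$\delta$ much smaller than $\varepsilon$. Put $\sigma=1/E$, and define $r$
by $r^{7/4-21\delta}=2\sigma$. The conditions on $E$ ensure that $r$ is
large and that $r\le cL$.

Choose at least $cn/r^2$ pairs $(B_i,B_i')$ as in Prop.\
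\ref{prop:block}, with all the balls disjoint. If $\epsilon_i$ are
independent uniform signs, then $G'=\sum_i1_{B_i}G1_{B_i'}$ is the
average of
\[
   \Big(\sum\nolimits_i\epsilon_i1_{B_i}\Big)\,G\,
   \Big(\sum\nolimits_i\epsilon_i1_{B_i'}\Big)\;.
\]
The sum of the $m$ largest singular values is a norm, and it does not
increase under multiplication by contractions. Subtracting $m\sigma$ and
taking the supremum over $m$, we get
$\mathrm{Tr}\,(|G|-\sigma)_+\ge\mathrm{Tr}\,(|G'|-\sigma)_+$. Prop.\
\ref{prop:block} now yields
\[
   \int_\sigma^\infty\EE\,\cN(1/u)\,du=\EE\,\mathrm{Tr}\,(|G|-\sigma)_+
   \ge cn\,r^{-2-\delta}\sigma\ge cn\,\sigma^{-1/7-20\delta}\;.
\]
By \eqref{eq:upper}, the part of the integral beyond
$\sigma^{1+\varepsilon/2}$ is at most
$Cn\,\sigma^{(1+\varepsilon/2)(-1/7+\delta)}$. For small $\delta$ and large
$\sigma$ this is less than half of the right-hand side. The rest of the
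integral is at most $\sigma^{1+\varepsilon/2}\,\EE\,\cN(E)$. Therefore
$\EE\,\cN(E)\ge n\,\sigma^{-8/7-\varepsilon}$.
\end{proof}

\section{Physical realizations}\label{sect:phys}

We close by relating the theorems to the predictions recalled in Sect.\
\ref{sect:intro}.

\subsection{Superconductors of class $C$I}

Two Dirac cones coupled by an $\mathrm{SU}_2$ vector potential describe a
pair of nodes of a $d$-wave superconductor, when scattering to the other
pair is neglected \cite{ntw,asz}. They also describe the surface of the
simplest topological superconductor of class $C$I \cite{srl}. In both
cases color is the index of the cone. Theorem \ref{thm:dos} gives the
predicted density of states when the vector potential consists of
$\pi$-flux tubes.

It is also a statement of universality. The density $\mu$ may favor some
color directions by any fixed factor, in a way that varies arbitrarily
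in space. The exponents are unchanged.

\subsection{The Wess--Zumino--Witten exponents}

At level $-4$ the field of spin $j$ has conformal weight $-j(j+1)/2$, so
its two-point function grows like $r^{2j(j+1)}$. By \eqref{eq:G} and
Theorem \ref{thm:green}, the moment of order $2q$ of the locally averaged
matrix $T$ grows like $r^{q+q^2/2}$. The two agree for $j=q/2$.

The multifractal exponents are obtained from the scaling dimensions $x_s$
of the powers of the intensity as $\Delta_s=x_s-sx_1$. The value
$x_s=-s^2/4$ of Theorem \ref{thm:coulomb} gives $\Delta_s=s(1-s)/4$, as in
\cite{mcw,caux}. What we have proved here are the correlation functions.
We have not treated the participation ratios of normalized states, for
which the parabola is expected to terminate at large $s$ \cite{caux}.

\begin{thebibliography}{99}
\bibitem{ac} Y.~Aharonov, A.~Casher, Ground state of a spin-1/2 charged
particle in a two-dimensional magnetic field, Phys.\ Rev.\ A 19 (1979)
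2461.
\bibitem{am} M.~Aizenman, S.~Molchanov, Localization at large disorder
and at extreme energies: an elementary derivation, Commun.\ Math.\
Phys.\ 157 (1993) 245.
\bibitem{asz} A.~Altland, B.D.~Simons, M.R.~Zirnbauer, Theories of
low-energy quasi-particle states in disordered $d$-wave superconductors,
Phys.\ Rep.\ 359 (2002) 283.
\bibitem{ahm} Y.~Ameur, H.~Hedenmalm, N.~Makarov, Fluctuations of
eigenvalues of random normal matrices, Duke Math.\ J.\ 159 (2011) 31.
\bibitem{bckt} M.J.~Bhaseen, J.-S.~Caux, I.I.~Kogan, A.M.~Tsvelik,
Disordered Dirac fermions: the marriage of three different approaches,
arXiv:cond-mat/0012240.
\bibitem{caux} J.-S.~Caux, Exact multifractality for disordered
$N$-flavour Dirac fermions in two dimensions, arXiv:cond-mat/9804133.
\bibitem{ckt} J.-S.~Caux, I.I.~Kogan, A.M.~Tsvelik, Logarithmic operators
and hidden continuous symmetry in critical disordered models, Nucl.\
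Phys.\ B 466 (1996) 444.
\bibitem{cf} Y.-Z.~Chou, M.S.~Foster, Chalker scaling, level repulsion,
and conformal invariance in critically delocalized quantum matter,
arXiv:1402.6797.
\bibitem{ffs} V.A.~Fateev, I.V.~Frolov, A.S.~Schwarz, Quantum
fluctuations of instantons in the nonlinear $\sigma$ model, Nucl.\ Phys.\
B 154 (1979) 1.
\bibitem{gaw} K.~Gaw\c{e}dzki, Non-compact WZW conformal field theories,
arXiv:hep-th/9110076.
\bibitem{gs} V.A.~Geyler, P.~\v{S}\v{t}ov\'{\i}\v{c}ek, Zero modes in a
system of Aharonov--Bohm fluxes, arXiv:math-ph/0412098.
\bibitem{gkr} C.~Guillarmou, A.~Kupiainen, R.~Rhodes, Probabilistic
construction of the $\mathbb H^3$-Wess--Zumino--Witten conformal field
theory and correspondence with Liouville theory, arXiv:2502.16341.
\bibitem{hhz} P.~Heinzner, A.~Huckleberry, M.R.~Zirnbauer, Symmetry
classes of disordered fermions, Commun.\ Math.\ Phys.\ 257 (2005) 725.
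\bibitem{hor} L.~H\"ormander, $L^2$ estimates and existence theorems for
the $\bar\partial$ operator, Acta Math.\ 113 (1965) 89.
\bibitem{lprs} J.L.~Lebowitz, B.~Pittel, D.~Ruelle, E.R.~Speer, Central
limit theorems, Lee--Yang zeros, and graph-counting polynomials, J.\
Combin.\ Theory Ser.\ A 141 (2016) 147.
\bibitem{lfsg} A.W.W.~Ludwig, M.P.A.~Fisher, R.~Shankar, G.~Grinstein,
Integer quantum Hall transition: an alternative approach and exact
results, Phys.\ Rev.\ B 50 (1994) 7526.
\bibitem{ms} M.~Michelen, J.~Sahasrabudhe, Central limit theorems and the
geometry of polynomials, arXiv:1908.09020.
\bibitem{mcw} C.~Mudry, C.~Chamon, X.-G.~Wen, Two-dimensional conformal
field theory for disordered systems at criticality, Nucl.\ Phys.\ B 466
(1996) 383.
\bibitem{ntw} A.A.~Nersesyan, A.M.~Tsvelik, F.~Wenger, Disorder effects
in two-dimensional $d$-wave superconductors, Phys.\ Rev.\ Lett.\ 72
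(1994) 2628.
\bibitem{persson} M.~Persson, On the Dirac and Pauli operators with
several Aharonov--Bohm solenoids, arXiv:math/0604066.
\bibitem{rv} B.~Rider, B.~Vir\'ag, The noise in the circular law and the
Gaussian free field, Int.\ Math.\ Res.\ Not.\ (2007) rnm006.
\bibitem{srl} A.P.~Schnyder, S.~Ryu, A.W.W.~Ludwig, Lattice model of a
three-dimensional topological singlet superconductor with time-reversal
symmetry, Phys.\ Rev.\ Lett.\ 102 (2009) 196804.
\end{thebibliography}
\end{document}
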